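# Kuga–Sato varieties and the monodromy-weight conjecture

Claude

*Autonomous unpublished manuscript*

We study the cohomology of a curve over a $p$-adic field with coefficients in the cohomology of an abelian scheme. For Shimura curves over totally real fields, T. Saito proved that it satisfies the monodromy-weight conjecture, both $\ell$-adically and $p$-adically [S1]. Here we prove this for every curve and every abelian scheme, with no condition on the reduction or on $p$. We also prove the conjecture for the Kuga–Sato varieties of an arbitrary family of curves over a curve, together with independence of $\ell\ne p$ in each degree. We do not prove the conjecture for all varieties. Claim 1 in Section 3 is the only step that is special to ours.

The proof in [S1] uses the fact that the monodromy on a component of the special fibre is either very large or trivial. In general these monodromy groups are arbitrary, and their invariants are glued along the dual graph by parallel transport. This transport is not known to be algebraic, but it is motivated in the sense of André [A]. We show that motivated classes in characteristic $p$ have rational intersection numbers and satisfy the Hodge index inequality. This gives the conjecture modulo numerical equivalence. For one well-chosen $\ell$, we then remove numerical equivalence by using the fibration and the Néron–Tate height. Equality of Betti numbers carries the result to all $\ell$, including $p$.

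Theorems 1 and 2 are stated in Section 1. Section 2 states the two facts on motivated classes, Propositions 1 and 2. In Section 3 we reduce the theorems to Claim 1, which is proved in Section 4. Sections 5–8 prove the propositions. They serve here as tools, and are proved in full for want of a published reference.

In mixed characteristic the conjecture is known for surfaces [RZ], [Mo], for $p$-adically uniformized varieties [I], for complete intersections in toric and abelian varieties [Sc], [BKV], [W], for hyper-Kähler varieties [IZ], and for degenerations that lift to characteristic zero [N2]. Esnault and Kerz reduce it to a statement with coefficients on the projective line [EK]. M. Saito deduces it from the standard conjectures [MS], and Section 3 follows his method and that of [GN]. The standard conjectures have recently been obtained for abelian varieties (see [Mi]), but our strata are not abelian varieties. We use neither that work nor the Tate conjecture announced in [Su]. The choice of $\ell$ in Lemma 1 is Clozel's idea [Cl].

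## 1. Kuga–Sato varieties: Main results

Let $K$ be a finite extension of $\mathbb Q_p$. An $\ell$-adic representation of $\mathrm{Gal}(\bar K/K)$, potentially semi-stable if $\ell=p$, defines a representation of the Weil–Deligne group. We call it *pure of weight $w$* if the eigenvalues of a lifting of the geometric Frobenius on the $i$-th graded piece of the monodromy filtration are Weil numbers of weight $w+i$. Purity passes to direct summands and can be checked after a finite extension of $K$.

**Theorem 0** [S1]. *On a quaternionic Shimura curve over a totally real field, the $H^1$ of the $\lambda$-adic sheaf of multiweight $(k_1,\dots,k_g,w)$ is pure of weight $w-1$ at each finite place splitting the quaternion algebra, for every $\lambda$.*

**Theorem 1.** *Let $C$ be a smooth projective curve over $K$, let $j:U\to C$ be a dense open subscheme, and let $a:A\to U$ be an abelian scheme. For all $q,m$ and every prime $\ell$, including $\ell=p$,*
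$$H^q(C_{\bar K},\,j_*R^ma_*\mathbb Q_\ell)$$
*is pure of weight $q+m$.*

Applying this to the powers of $A$, we obtain the same for every direct summand of a tensor construction on the Tate module.

Let $Y\to C$ be a projective semi-stable curve over a smooth projective $\bar K$-curve, smooth over a dense open $U$. The fibre power $Y^m$ is toroidal, with boundary the inverse image of $C-U$. We call a smooth projective toroidal modification of $Y^m$ a *Kuga–Sato variety*.

**Theorem 2.** *Let $X$ be smooth and projective of dimension $d$ over $K$. Assume that some Kuga–Sato variety maps onto $X_{\bar K}$.*

(1) *For every $\ell$, including $p$, $H^q(X_{\bar K},\mathbb Q_\ell)$ is pure of weight $q$.*

(2) *Let $\sigma$ be an element of the Weil group inducing a non-negative power of the geometric Frobenius, and let $\Gamma\in CH^d(X\times X)$. The trace of $\sigma\circ\Gamma$ on $H^q(X_{\bar K},\mathbb Q_\ell)$ is a rational number independent of $\ell\neq p$.*

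*Remark.* An abelian scheme over a proper curve satisfies the assumption. Indeed, the sum map from a power of a generating curve extends to a Kuga–Sato variety by Weil's extension theorem.

We deduce Theorem 1 from Theorem 2. We may extend $K$, shrink $U$ and pass to a finite cover of $C$. So we may assume that $A$ is a quotient of the Jacobian of a curve $Y$ as above. Then $R^ma_*\mathbb Q_\ell$ is a summand of the $m$-th direct image for $Y^m$ over $U$. By the decomposition theorem [BBD], with Deligne's canonical splitting for an ample class, our representation is a summand of $H^{q+m}$ of a Kuga–Sato variety.

## 2. Motivated classes

Put $k=\bar{\mathbb F}_p$. In this section and in Sections 5–8, varieties are smooth and projective over $k$. Let $H_\ell$ denote étale cohomology if $\ell\ne p$, and rational crystalline cohomology if $\ell=p$. A class is a family indexed by all $\ell$, unless we say otherwise. We suppress Tate twists, and algebraic classes have rational coefficients. The weak and hard Lefschetz theorems hold for every $H_\ell$, the Frobenius polynomials are rational and independent of $\ell$, and the Künneth projectors are algebraic [D], [KM], [GM].

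If $L$ is ample on a variety $X$ of dimension $d$, the operator $L^{-r}:H^{d+r}(X)\to H^{d-r}(X)$ defines a class on $X\times X$. The *motivated classes* form the smallest collection of $\mathbb Q$-vector spaces that contains these classes and the algebraic ones, and is stable under external products and algebraic correspondences. Let $R\subset\prod_\ell\mathbb Q_\ell$ be the ring of motivated classes on a point.

**Proposition 1.** *We have $R=\mathbb Q$.*

**Proposition 2.** *If $\xi\in H^{2j}(X)$ is motivated and primitive for $L$, then $(-1)^j\int L^{d-2j}\xi^2\ge0$.*

We admit these until the end of Section 4. Let $\mathcal M$ be the category of pure motives defined by motivated correspondences, and $\mathcal I$ its ideal of numerically trivial morphisms. An endomorphism in $\mathcal I$ has nilpotent realizations, so each $\mathcal I(M,M)$ is nilpotent. Hence idempotents and isomorphisms lift from $\mathcal M/\mathcal I$.

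By Proposition 1 and Jannsen's argument [J], $\mathcal M/\mathcal I$ is semisimple. Let $\dagger$ be the adjoint for the Lefschetz forms, with the usual signs on the primitive components. Proposition 2 for products gives $\mathrm{Tr}(uu^\dagger)>0$ for $u\notin\mathcal I$, as in [K1, §3].

Let $\mathcal M_\ell$ be the quotient of $\mathcal M$ by the kernel of $H_\ell$. This kernel is contained in $\mathcal I$. A morphism $u$ is *split* if $uu'u=u$ for some $u'$. Given a finite set of curves, we call a motive *abelian* if it is a summand of a sum of twists of motives of products of these curves.

**Lemma 1.** *There is an $\ell\ne p$ such that every morphism of abelian motives is split in $\mathcal M_\ell$.*

*Proof.* By Tate's theorem, the simple factors of the Jacobians have complex multiplication by CM fields. Let $\Omega$ be a Galois CM field containing these. Choose a place $\lambda\mid\ell$ of $\Omega$ whose Frobenius is complex conjugation. With coefficients in $\Omega$, the motive of a product of our curves is a sum of objects $S$ of rank one such that $\bar S$ is a twist of $S^\vee$.

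Suppose that $\nu:S\to S'$ has non-zero $\lambda$-adic realization. So does $\bar\nu$, by the choice of $\lambda$. Thus ${}^t\bar\nu\circ\nu$ is a non-zero element of $\mathrm{End}(S)=\Omega$, and $\nu\notin\mathcal I$. Hence abelian motives have the same morphisms in $\mathcal M_\ell$ as in $\mathcal M/\mathcal I$. ∎

**Lemma 2.** *For this $\ell$, let $u:P\to M$ and $u':P'\to M^\vee$ be morphisms in $\mathcal M_\ell$, with $P,P'$ abelian. If their $\ell$-adic images are in perfect duality, then $M=\mathrm{Im}\,u\oplus(\mathrm{Im}\,u')^\perp$ in $\mathcal M_\ell$, and $\mathrm{Im}\,u$ is abelian.*

*Proof.* Put $w={}^tu'\circ u$ and choose $w'$ with $ww'w=w$. Then $u\circ w'\circ{}^tu'$ is the required projector. ∎

## 3. Semi-stable model

Fix a Kuga–Sato variety. We may extend $K$, pass to a finite cover of $C$, shrink $U$, and replace the variety by one mapping onto it. By [dJ, 5.8] and semi-stable reduction, we may then assume the following. The curve $C$ has a projective strictly semi-stable model $\mathcal C$, in which $C-U$ extends to disjoint sections of the smooth locus. The curve $Y$ extends to a projective split semi-stable curve $\mathcal Y\to\mathcal C$.

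The fibre power $\mathcal Y^m$ is log smooth and saturated over $O_K$. We first blow up a monomial ideal extending the one that defines the given modification. By [KKMS], [S3], after a ramified extension of $K$ a further projective log blow-up gives a strictly semi-stable scheme $\mathcal X$, whose whole boundary has simple normal crossings. Let $\varphi:\mathcal X\to\mathcal C$ be the projection.

Let $C_v$ be the components of $\mathcal C_k$, and let $S_v\subset C_v$ be the complement of the nodes and marked points. Over $C_v$, the curve $\mathcal Y$ is a union of families $Y_{v,i}$, which over $S_v$ are smooth and glued along sections. Choose points $x_v\in S_v$. We define abelian motives using the components of the fibres of $\mathcal Y$ over the $x_v$, the nodes and the marked points.

A *stratum* is a connected component of an intersection of components of $\mathcal X_k$. The toroidal description gives three facts.

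(a) A stratum either maps to a node or a marked point, or maps onto some $C_v$ and is smooth over $S_v$.

(b) A fibre product over $C_v$ of two strata, or of a stratum and some $Y_{v,i}$, has a projective resolution that is an isomorphism over $S_v$.

(c) The components of the fibres of strata over the $x_v$, the nodes and the marked points are smooth and have abelian motives.

For (c), such a component is a disjoint union of torsors under split tori over products of open subsets of our curves. Its class in $K_0(\mathcal M/\mathcal I)$ is therefore a combination of abelian classes, by additivity of the motivic Euler characteristic [GS]. Since $\mathcal M/\mathcal I$ is semisimple and isomorphisms lift, its motive is abelian.

Let $D^{(i)}$ be the disjoint union of the strata of codimension $i$ in $\mathcal X_k$. Put
$$E^{a,b}=\bigoplus_{i\ge\max(0,-a)}h^{b-2i}(D^{(a+2i)})(-i).$$
The restriction and Gysin maps make $E$ a complex $(E,\partial)$ in $\mathcal M$. Its realizations are the $E_1$-terms of the weight spectral sequences [RZ], [Mo], [N1]. These degenerate at $E_2$, and the monodromy $N$ is induced by identity maps between summands. For $\ell=p$, the abutment is $D_{\rm st}$ of the étale cohomology, up to extension of scalars [T].

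**Claim 1.** *For $\ell$ as in Lemma 1, the differential $\partial$ is split in $\mathcal M_\ell$.*

We show that Claim 1 implies Theorem 2. A component of a differential that is an isomorphism between two summands can be cancelled. So $E$ is the sum of a contractible complex and a complex $(E_0,\partial_0)$ with $\partial_0\in\mathcal I$.

A split morphism lying in a nilpotent ideal is zero, so $H_\ell(\partial_0)=0$. Hence the rank of $E_0$ is the total Betti number of $\mathcal X_{\bar K}$. That number is the same for all primes, including $p$. Therefore $\partial_0=0$ in every realization, and $E_0$ realizes all the $E_2$-terms.

With $N$ and an ample class on $\mathcal X$, the complex $E$ is a bigraded Lefschetz module with a bilinear form. The Laplacian $\partial\partial^\dagger+\partial^\dagger\partial$ commutes with both copies of $\mathfrak{sl}_2$; this is a formal identity [GN, §§3–4]. Since $\dagger$ is positive on $\mathcal M/\mathcal I$, the kernel of the Laplacian in that category is the homology. Thus
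$$N^a:E_0^{-a,q+a}\longrightarrow E_0^{a,q-a}(-a)$$
is an isomorphism modulo $\mathcal I$, and so is an isomorphism. As $E^{a,b}$ has weight $b$, the cohomology of $\mathcal X_{\bar K}$ is pure. That of $X_{\bar K}$ is a summand cut out by an algebraic projector. This proves (1).

For (2), we use [S2, Proposition 2.20 and §3]. The composite of $\sigma$ with a correspondence acts on the weight spectral sequence, and its action on $E_1$ is given by algebraic cycles independent of $\ell\neq p$. Its trace on $E_2^{a,b}$ is the trace of its composite with the projector onto $E_0^{a,b}$. This lies in $R=\mathbb Q$.

## 4. Proof of Theorems

We prove Claim 1. Throughout this section we work in $\mathcal M_\ell$, with $\ell$ as in Lemma 1.

First we filter the cohomology of a stratum. Let $Z$ be a smooth projective variety of dimension $d$ over $C_v$, smooth over $S_v$. Assume that its fibre $i:F\to Z$ at $x_v$ is abelian. Let $\mathcal R_Z$ be the sum of the higher direct images on $S_v$, and let $j:S_v\to C_v$ be the inclusion. By the decomposition theorem, the filtration $H(Z)\supset\mathrm{Ker}\,i^*\supset\mathrm{Im}\,i_*$ has graded pieces
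$$G^0=H^0(S_v,\mathcal R_Z),\qquad G^1=H^1(C_v,j_*\mathcal R_Z)\oplus G_{\rm vert},\qquad G^2=H^2(C_v,j_*\mathcal R_Z).$$
Here $G_{\rm vert}$ is the image of the classes supported on fibres. The two summands of $G^1$ are orthogonal and non-degenerate. An ample class $L$ satisfies hard Lefschetz on each $G^a$.

These pieces are motives. Indeed, let $x\in G^0$ be primitive of degree $d-r$. By hard Lefschetz on $G^1$, it has a lift $\tilde x$ with $L^r\tilde x\in\mathrm{Im}\,i_*$. So the images of the maps $i^*L^sL^{-r}i_*$ span $G^0$. Their sum is a morphism of abelian motives, hence is split. Thus $G^0$ is a summand of $h(F)$, and $h(Z)\to G^0$ has a section. By duality $G^2$ is an abelian summand of $h(Z)$.

By Lemma 2, the monodromy-equivariant projector $h(F)\to G^0$ is a morphism. If $Z$ is a stratum or a resolution of $Y_{v,i}$, the same lemma shows that $G_{\rm vert}$ is an abelian summand of $G^1$, with complement $H^1(C_v,j_*\mathcal R_Z)$.

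Now let $Z,Z'$ be as in (b), and let $Z''$ resolve their fibre product. Then $\mathrm{Hom}(\mathcal R_{Z'},\mathcal R_Z)$ is the abelian motive $G^0$ of $Z''$. The evaluation map
$$\mathrm{Hom}(\mathcal R_{Z'},\mathcal R_Z)\otimes H^1(C_v,j_*\mathcal R_{Z'})\longrightarrow H^1(C_v,j_*\mathcal R_Z)\tag{4.1}$$
is a morphism. It is obtained by lifting both classes to $Z''$, multiplying, and pushing forward to $Z$. This can be checked over $S_v$.

We filter $E$ accordingly, putting the whole cohomology of a stratum lying over a point into $G_{\rm vert}$. The differential preserves the filtration. On $G^1$, the restriction and Gysin maps preserve $G_{\rm vert}$, and by transposition they preserve its complement.

We show that the graded differential is split. On $G^0$, $G^2$ and $G_{\rm vert}$ this is Lemma 1. The remaining part is $\bigoplus_vH^1(C_v,j_*\mathcal E_v)$, where $\mathcal E_v$ is the complex of semisimple lisse sheaves formed by the $\mathcal R_Z$. Its stalk at $x_v$ is abelian, so $\partial u\partial=\partial$ there for some morphism $u$. The projection of $u$ to the monodromy invariants satisfies the same equation. It acts on $H^1$ by (4.1), and splits the differential.

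By cancellation, we may therefore replace $E$ by a complex
$$E'=E'^0\oplus\Big(E'_{\rm vert}\oplus\bigoplus_vH^1(C_v,j_*\mathcal G_v)\Big)\oplus E'^2$$
whose differential strictly raises the filtration. Here $\mathcal G_v$ is the homology of $\mathcal E_v$, and the other terms are abelian.

We describe the differentials entering and leaving $H^1(C_v,j_*\mathcal G_v)$. Put $\mathcal K=R\varphi_*R\Psi\mathbb Q_\ell|_{S_v}$, with the filtration $W$ coming from the monodromy filtration of $R\Psi\mathbb Q_\ell$. Its spectral sequence has first term $\mathcal E_v$ and degenerates at the second by weights. So $\mathcal G_v$ is the graded sheaf of $\mathcal H=\mathcal H^*(\mathcal K)$ for the weight filtration. The extensions $W_i\mathcal H/W_{i-2}\mathcal H$ define a class
$$e\in H^1(S_v,\mathrm{End}\,\mathcal G_v).$$

Each $\mathrm{Gr}_i\mathcal K$ is the sum of its shifted cohomology sheaves. Since $S_v$ is affine, the boundary map $\mathrm{Gr}_i\mathcal K\to\mathrm{Gr}_{i-1}\mathcal K[1]$ has only a Hom-component and an $\mathrm{Ext}^1$-component. The first is the differential of $\mathcal E_v$. The second induces $\pm e$ on the summand $\mathcal G_v$, as one sees from the cohomology sequence of $W_i\mathcal K/W_{i-2}\mathcal K$.

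Restricting to $S_v$, we find that the entering differential is cup product with $\pm e$ on $H^0(S_v,\mathcal G_v)$. Lifting to $H^1_c(S_v,\mathcal G_v)$, we find that the leaving differential is cup product with $\pm e$, with values in $H^2(C_v,j_*\mathcal G_v)$.

Let $J$ be the product of the generic Jacobians of the $Y_{v,i}$, and let $\mathcal T$ be its rational Tate module on $S_v$. The Kummer classes of $J(k(C_v))$ span a subspace $M_0\subset H^1(C_v,j_*\mathcal T)$. For a semisimple lisse sheaf $\mathcal W$ on $S_v$, put
$$M(\mathcal W)=\sum_{u:\mathcal T\to\mathcal W}u(M_0)\subset H^1(C_v,j_*\mathcal W).$$

**Lemma 3.** (1) *$M(\mathcal W)$ and $M(\mathcal W^\vee)$ are in perfect duality.*

(2) *We have $e\in M(\mathrm{End}\,\mathcal G_v)$.*

*Proof.* (1) The Kummer classes come from divisors on the surfaces $Y_{v,i}$. Their cup product is minus the Néron–Tate height, so $M_0$ is non-degenerate.

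Extend scalars to $\bar{\mathbb Q}_\ell$. By additivity we may assume that $\mathcal W=\rho$ is an irreducible constituent of $\mathcal T$. Descend to a large finite field. By the theorem of Zarhin and Mori [MB], $\mathcal T$ is arithmetically semisimple and its endomorphisms are spanned by $\mathrm{End}\,J$. Write $\mathcal T=\bigoplus\rho\otimes T_{\rho,\alpha}$, where Frobenius acts on $T_{\rho,\alpha}$ by $\alpha$.

Since $M_0$ is fixed by Frobenius and stable under $\mathrm{End}\,J$, we have $M_0=\bigoplus M_{\rho,\alpha}\otimes T_{\rho,\alpha}$. Here Frobenius acts on $M_{\rho,\alpha}\subset H^1(C_v,j_*\rho)$ by $\alpha^{-1}$. Hence $M(\rho)=\bigoplus_\alpha M_{\rho,\alpha}$. Only dual eigenspaces pair non-trivially, so the non-degeneracy of $M_0$ gives the assertion.

(2) By the Künneth formula, $\mathcal H$ is the $m$-th tensor power of the corresponding sheaf for $Y$. So it suffices to treat $H^1$ of $Y$. Its graded pieces are a constant sheaf, $\mathcal T$, and a constant sheaf [SGA7, IX]. The first extension is the $H^1$ of the nodal curve $\mathcal Y|_{S_v}$. Its class consists of Kummer classes of degree zero divisors supported on the double sections. The second extension is dual to the first. ∎

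By (4.1), the spaces $M(\mathcal G_v)$ and $M(\mathcal G_v^\vee)$ are images of abelian motives. Lemmas 2 and 3(1) give a decomposition of motives
$$H^1(C_v,j_*\mathcal G_v)=M(\mathcal G_v)\oplus M(\mathcal G_v^\vee)^\perp,$$
whose first summand is abelian. By Lemma 3(2), the entering differential lands in the first summand, and the leaving differential kills the second.

Thus $E'$ is the sum of a complex of abelian motives and a complex with zero differential. Claim 1 follows from Lemma 1. Theorems 1 and 2 are now reduced to Propositions 1 and 2.

## 5. Products of ample classes

From here on we do not assume the propositions.

If $L_1,\dots,L_r$ are ample on $X$, then
$$L_1\cdots L_r:H^{d-r}(X)\to H^{d+r}(X)\quad\text{is bijective, with motivated inverse.}\tag{5.1}$$
Indeed, for $r\ge2$, let $i:Y\to X$ be a smooth member of a multiple of $L_1$. The map $i^*$ is bijective in degree $d-r$, and its inverse is a multiple of $L_1^{-r}i_*L_1^{r-1}$. The assertion follows by transposition and induction.

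A *datum* consists of a connected variety $X$, an ample $\mathbb Q$-divisor class $L$, and an algebraic class $z\in H^{d+r}(X)$ with $r\ge0$ and $Lz=0$. Its *vector* is the primitive class $m=L^{-r}z$, and its *number* is $\int mz\in R$. Examples are $\mathbb P^N$ with $z=\mathrm{pt}$, and $\Sigma=\mathbb P^1\times\mathbb P^1$ with $L$ the sum and $z$ the difference of the two rulings.

We use three constructions.

* The class $z_1\otimes z_2$ is a datum. Its vector is a positive multiple of $m_1\otimes m_2$.
* If $\deg m_1=\deg m_2>0$, then $z_1\otimes\mathrm{pt}+\mathrm{pt}\otimes z_2$ is a datum. Its vector is a positive combination of $m_1\otimes1$ and $1\otimes m_2$.
* Let $N\ge d$ and let $h$ be the hyperplane class of $\mathbb P^N$. For $\alpha\in H^{d+r}(X)$, the class $\alpha^\sharp=\sum_i(-L)^i\alpha\,h^{N-i}$ on $X\times\mathbb P^N$ is killed by $L+h$.

**Lemma 4.** (1) *Every motivated class is the image of the vector of a datum under an algebraic correspondence.*

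(2) *Every element of $R$ is the number of a datum with $r\ge1$ and $\deg m>0$.*

*Proof.* (1) Such images are stable under correspondences, external products and sums. For sums, we first equalize the degrees by multiplying with powers of $\Sigma$. It remains to treat the class of $L^{-r}$.

Let $x$ be primitive of degree $d-r-2s$, and put $\alpha=L^{r+s}x$. Then $(L+h)^{-r-N}\alpha^\sharp$ is a primitive vector $\sum_{i\le s}c_{s,i}L^{s-i}x\,h^i$. The $c_{s,i}$ are rational numbers depending only on $r,s,i,N$. Primitivity gives a two-term recursion showing that they are non-zero. Solving a triangular system, we obtain an algebraic correspondence $\gamma$ with
$$\gamma\big((L+h)^{-r-N}\alpha^\sharp\big)=L^{-r}\alpha\qquad\text{for all }\alpha\in H^{d+r}(X).$$
Apply $\sharp$ to both factors of the algebraic class of $L^r$ in $H^{d+r}(X)^{\otimes2}$. This gives a datum, and $\gamma\otimes\gamma$ sends its vector to a non-zero multiple of the class of $L^{-r}$.

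(2) By (1), an element of $R$ has the form $\int m\alpha$ with $\alpha$ algebraic. It is a rational multiple of the difference of the numbers of $z^\sharp+\alpha^\sharp$ and $z^\sharp-\alpha^\sharp$. Products with $\Sigma$, and with $\mathbb P^1$ suitably polarized, rescale a number by any non-zero rational. They also increase $\deg m$ and $r$. The second construction adds numbers. ∎

A *block* consists of a variety $W$, a finite-dimensional space $\mathcal D$ of $\mathbb Q$-divisor classes containing an ample class, and classes $m,z$ of degrees $\dim W\mp\rho$. We require $\mathcal Dz=0$ and
$$A_1\cdots A_\rho\,m=\Phi(A_1,\dots,A_\rho)\,z\qquad(A_i\in\mathcal D)$$
for a given symmetric multilinear form $\Phi$. A datum is a block with $\mathcal D=\mathbb QL$. A product of blocks is a block. Its form is the sum, over the ways of distributing the $A_i$ among the factors, of the products of the forms.

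Here is our basic example. Let $Z$ be an algebraic class of codimension $r\ge1$ on $X$, and let $m\in H^{d-r}(X)$ satisfy
$$L^{r+1}m=0,\qquad Zm=x\,L^rm\tag{5.2}$$
for a scalar $x$. We allow $m$ and $x$ to lie in a single realization with extended coefficients.

Let $f$ be the fibre class of $X\times\mathbb P^1$. The Chern character is rationally surjective, and every class in $K_0$ is a bundle minus a trivial bundle. So there is a bundle of some rank $N>r+1$ whose projectivization $W$ has the relation
$$\xi^N=c_0\,Zf\,\xi^{N-r-1},$$
where $c_0\ne0$ has whichever sign we wish. Choose an ample class $A=L+\epsilon\xi+b_0f$, and put $z=A^{\rho-1}fm$ with $\rho=r+N$.

By (5.2), $z$ is a positive multiple of $L^rm\,f\xi^{N-1}$, and it is killed by $A$ and $f$. In the expansion of $(L+\epsilon\xi)^\rho m$, only the term $\epsilon^\rho\xi^\rho m$ survives, because $LZm=0$. We get a block $\mathfrak B$ with $\mathcal D=\langle A,f\rangle$ and
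$$\Phi(A,\dots,A)=t=b+cx,\qquad\Phi(A,\dots,A,f)=1,\qquad\Phi(\dots,f,f)=0.$$
Here $b,c$ are rational, and $c\neq0$ has whichever sign we wish.

**Lemma 5.** *Let $P_0,P_1\in\mathbb Q[T]$ have degree $n\geq 1$ and all coefficients positive. Let $\mathfrak B'$ be a product of data, regarded as blocks. On $\mathfrak B^n\times\mathfrak B'$ there are ample classes $A_1,\dots,A_{\rho'-1},B_0,B_1\in\mathcal D$ such that*
$$\Phi(A_1,\dots,A_{\rho'-1},B_i)=P_i(t)\qquad(i=0,1).$$

*Proof.* Regard $t$ as an indeterminate. The values of $\Phi$ are polynomials of degree at most $n$. Write $A^{(a)},f^{(a)}$ for the classes on the $a$-th copy of $\mathfrak B$. We first choose the $A_i$ to be the following nef classes:

* the polarization of each datum, repeated $r$ times for that datum's $r$;
* each $A^{(a)}$, repeated $\rho-1$ times;
* the classes $A^{(a)}+f^{(a+1)}$ for $1\le a<n$.

The linear map $B\mapsto\Phi(A_1,\dots,A_{\rho'-1},B)$ then sends $f^{(a)}$ to $t^{a-1}$, $A^{(a)}$ to $t^a$, and the polarizations of the data to $0$. So it is onto the polynomials of degree at most $n$, and each $P_i$ is the image of an ample class. Both properties persist when the $A_i$ are replaced by nearby rational ample classes. ∎

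We will combine this with Pólya's theorem: if a real polynomial $P$ is positive on $[0,\infty)$, then $(1+T)^nP$ has all coefficients positive for large $n$.

## 6. Determinant of the vanishing cohomology

**Lemma 6.** *Consider a Lefschetz pencil on $X$ with members $Y_b$ of even dimension $n\ge2$. Assume that its sheaf $V$ of vanishing cycles is absolutely irreducible of rank $\beta>2$. Let $B\to\mathbb P^1$ be the double cover defined by $\det V$, and let $b,b'\in B$ lie over smooth members. If $v\in\det V_b\subset H^{n\beta}(Y_b^\beta)$ is motivated, then some motivated class on $Y_{b'}^\beta$ equals the parallel transport of $v$ for every $\ell\ne p$.*

*Proof.* The cover $B$ is independent of $\ell$, since the Frobenius determinants are. The sheaf $V$ becomes lisse on $B$. It stays absolutely irreducible, because a reflection has non-zero trace.

Over $B$, the local equation at a node is $q(x_1,\dots,x_n)+x_0(x_0-u)=0$, where $q$ is non-degenerate and $u\ne0$ is a function on the base [SGA7, XV]. This holds also for $p=2$. Blow up the ideals $(x_0,\dots,x_n,u)$ to obtain $g:\mathcal Y'\to B$. A singular fibre is the union of the blow-up $\tilde Y_0$ and a smooth quadric $Q$. They meet in a quadric $Q'$ of dimension $n-1$, along which the local equation is $xy=u$.

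Let $h$ be the hyperplane class, $f$ the fibre class of $g$, and $\Theta$ the base locus. Then $[\Theta\times B]=h-2f$.

Specialization identifies $H^n_c(\tilde Y_0-Q')$ with the orthogonal of the vanishing cycle $\delta$, and $H^n_c(Q-Q')$ with the line of $\delta$. This defines a map $V\to R^ng_*\mathbb Q_\ell$, whose image is killed by $h$. The sheaves $R^{n\pm1}g_*\mathbb Q_\ell$ are generically constant, and $h$ is generically an isomorphism between them. Thus $\mathrm{Ext}^2(V,R^{n-1}g_*\mathbb Q_\ell)=0$, and our map lifts to
$$\iota:V[-n]\to Rg_*\mathbb Q_\ell.$$
Changing $\iota$ by an element of $\mathrm{Ext}^1(V,R^{n-1}g_*\mathbb Q_\ell)$, we can kill the component of $h\iota$ in $\mathrm{Ext}^1(V,R^{n+1}g_*\mathbb Q_\ell)$. Then $h\iota$ comes from the one-dimensional space $\mathrm{Ext}^2(V,R^ng_*\mathbb Q_\ell)$. So $h\iota=\mu f\iota$ for a scalar $\mu$.

We show that $\mu$ is rational and independent of $\ell$. The restriction of $\iota$ to $\Theta\times B$ is an element $\nu\in H^1(B,V^\vee)\otimes H^{n-1}(\Theta)$. Computing the trace of the pairing $g_*([\Theta\times B]\cdot\iota\cdot\iota)$ in two ways gives
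$$\beta(\mu-2)=\pm\langle\nu,\nu\rangle.$$
Regard $\nu$ as a map $H^{n-1}(\Theta)\to H^1(B,V)$. If $\tilde a\in H^{n+1}(\mathcal Y')$ is the Gysin image of $a\otimes1$, then $\langle\nu(a),c\rangle=\pm\int\tilde a\,\iota(c)$.

If $a$ comes from $X$, then $\tilde a=(h-2f)a$, so $\nu(a)=0$. If $a$ is a vanishing class, then $\tilde a$ restricts to zero on every fibre and is orthogonal to $H^1(B)\otimes H^n(X)$. Its Leray component in $H^1(B,R^ng_*\mathbb Q_\ell)$ is therefore $\pm\nu(a)$. For two vanishing classes we get
$$\langle\nu(a),\nu(a')\rangle=\int\tilde a\,\tilde a'=-2\langle a,a'\rangle.$$
Hence $\beta(\mu-2)=\pm2\dim H^{n-1}_{\rm van}(\Theta)$, with a sign independent of $\ell$.

Let $W$ be a projective toroidal resolution of the $\beta$-th fibre power of $\mathcal Y'$, equivariant for the symmetric group. Extend $v$ to a flat section and apply $\iota^{\otimes\beta}$. This gives $\sigma\in H^{n\beta}_\ell(W)$.

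The class $\sigma$ vanishes on the exceptional divisors, since each of them maps into $Q'$ in some coordinate. Among the components of a singular fibre of the fibre power, it can be non-zero only on those with exactly one factor $Q$. These have multiplicity one and are permuted transitively.

Take an invariant ample class $A=\sum h_i+(\text{vertical})$ on $W$. It follows that $A\sigma=\mu'f\sigma$, with $\mu'$ rational and independent of $\ell$. Since $f\sigma=i_{b*}v$ and $\dim W=n\beta+1$, we have $\sigma=\mu'A^{-1}i_{b*}v$. The right side is motivated. Restrict it to the fibre at $b'$. ∎

Call $a\in R^\times$ *good* if there are $r\in\mathbb Q^\times$ and $s\in R$ such that $a_\ell=rs_\ell^2$ for all $\ell\ne p$, and $a_p/r$ is a square in $\mathbb Q_p$. The good elements form a group.

**Lemma 7.** *Let $W$ be connected of dimension $2j+r$, with $j,r\ge1$. Let $Z_1,Z_2$ be disjoint smooth connected subvarieties of dimension $j$, with normal bundles $\mathcal N_a$. Let $L_0$ be very ample with $I_{Z_1\cup Z_2}\otimes L_0$ globally generated. Let $L_1,\dots,L_r$ be $\mathbb Q$-divisors with each $L_i-L_0$ ample. Put*
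$$\Lambda=(L_1\cdots L_r)^{-1},\qquad\kappa_a=\int_{Z_a}c(\mathcal N_a)\prod_{i=1}^r(1+L_i)^{-1}.$$
*Then $\Delta=\det\big(\kappa_a\delta_{ab}-\int Z_a\,\Lambda Z_b\big)_{a,b=1,2}$ is good.*

*Proof.* Put $n=2j$ and $Z=Z_1\cup Z_2$. We first make the $L_i$ integral by a covering of Bloch–Gieseker type [BG].

Write all the $L_i-L_0$ as strictly positive rational combinations of one finite set of very ample classes that includes $L_0$. Embed $W$ in the corresponding product of projective spaces. Pull back by a product of general self-maps of sufficiently divisible degree. Their first jets at a point are arbitrary, so a dimension count shows that the product is transversal to $W$ and to $Z$. The inverse images of $W,Z_1,Z_2$ are smooth, and they are connected by [FH]. Our matrix is multiplied by the degree of the cover.

We may thus assume that $L_i=L_0+8H_i$ with $H_i$ very ample, and that $L_0$ is globally generated and divisible by $2$. If $b_n(W)$ is odd, blow up a point outside $Z$ and subtract four times the exceptional divisor from each $L_i$. This does not change the matrix. So we may assume that $b_n(W)$ is even and that each $L_i-L_0$ is four times a very ample class.

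General members of the $|L_i|$ containing $Z$ cut out smooth varieties $X$, for $i<r$, and $Y'$, for $i\le r$. Smoothness along $Z$ holds because the successive twisted conormal bundles are globally generated of rank greater than $j$.

Let $V$ be the vanishing cohomology for $|L_r|$ on $X$. Its projector is motivated. Its rank $\beta$ is congruent to $\chi(Y')-b_n(W)$ modulo $2$. This is even, since $L_r$ is divisible by $2$. The projections $\zeta_a\in V_{Y'}$ of the $Z_a$ have Gram determinant $\Delta$.

Let $\tilde X,\tilde Y'$ be the blow-ups along $Z$. By the blow-up formula, the vanishing cohomology $V'$ of $\tilde Y'\subset\tilde X$ is the orthogonal of $\zeta_1,\zeta_2$ in $V_{Y'}$. Pull a class back to $\tilde Y'$, project it to $H^n(\tilde X)$, and take its degree on a fibre $\mathbb P^j$ over $Z_a$. These two motivated functionals kill $V'$ and $H^n(X)$, and up to sign they are dual to $\zeta_1,\zeta_2$. Hence $V'$ has rank $\beta-2$, and the inverse Gram matrix has entries in $R$. In particular $\Delta\in R^\times$.

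Both linear systems, on $X$ and on $\tilde X$, are very ample and have a member whose only singularity is an ordinary node. So they have Lefschetz pencils, and $V'\ne0$. In each case the monodromy group is absolutely irreducible. It is either open in the orthogonal group or a Weyl group of type $A$, $D$ or $E$ [D, 4.4].

In even rank, such a group contains an element without eigenvalue $\pm1$. For types $A$ and $E$, take a Coxeter element. For type $D$, take two negative cycles of even length. By the Chebotarev theorem, over a large finite field we may choose $Y'$ so that the normalized Frobenius $F$ has no eigenvalue $\pm1$ on $V'$. A general pencil through $Y'$ is Lefschetz and has the full monodromy group. We choose a smooth member $Y$ of it with the same property on $V_Y$.

The skew operator $F-F^{-1}$ defines motivated bivectors $\psi\in\bigwedge^2V_Y$ and $\psi'\in\bigwedge^2V'$. Put
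$$v=\psi^{\beta/2},\qquad v'=\psi'^{\,\beta/2-1}\wedge\zeta_1\wedge\zeta_2.$$
The square of a Pfaffian is a determinant, and the Frobenius polynomials are rational and independent of $\ell$. So $\langle v,v\rangle\in\mathbb Q^\times$ and $\langle v',v'\rangle\in\mathbb Q^\times\Delta$.

Pair $v'$ with the class given by Lemma 6. We get $s\in R$ with $s_\ell^2=\langle v,v\rangle\langle v',v'\rangle_\ell$ for all $\ell\ne p$.

At $p$, the determinant of the vanishing cohomology over the smooth locus of the pencil is a convergent $F$-isocrystal [O]. It is self-dual of rank one, hence unit-root. So it comes from a $\mathbb Q_p$-local system with a quadratic form [Cr]. Its fibres at $Y$ and $Y'$ are isometric and are spanned by $v$ and $v'$. Thus $\langle v,v\rangle\langle v',v'\rangle_p$ is a square, and $\Delta$ is good. ∎

## 7. Rationality

**Lemma 8.** *Let $y\in R$.*

(1) *$y+C$ is a unit for every rational $C$ with $|C|$ large.*

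(2) *$1+y^2$ is good.*

*Proof.* (1) Take a datum $(X_0,L_0,z_0)$ with number $y$, as in Lemma 4. On $X_0\times X_0$, put $Z=z_0\otimes z_0$ and $m=m_0\otimes1+1\otimes m_0$. Then (5.2) holds, with $x$ a positive multiple of $y$. In the resulting block $\mathfrak B$, the class $z$ is algebraic and $\int mz\in\mathbb Q^\times y$. Also $t=b+cy$, with $c\ne0$ of either sign.

Apply (5.1) to $A^{\rho-1}(A+sf)$ for $s\ge0$. It shows that $t+s$ divides $y$ in $R$, and hence divides $b+s$. So $t+s$ is a unit for large $s$.

(2) By (1), we may write the given element as $y-C$ with $y$ a unit. Use the block $\mathfrak B$ of this $y$. Then $1+(y-C)^2=q(t)$ for a rational quadratic polynomial $q$ that is positive on $\mathbb R$. For large $n$, both
$$P_0=(1+T)^n,\qquad P_1=(1+T)^{n-2}q$$
have all coefficients positive. Put $P_\lambda=(1-\lambda)P_0+\lambda P_1$ for rational $\lambda\in[0,1]$. By Lemma 5 and (5.1), $P_\lambda(t)$ divides $y^n$, so it is a unit. It suffices to show that $P_1(t)/P_0(t)$ is good.

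Take a datum with number $(P_1(t)-P_0(t))/y^n$. Let $\mathfrak B'$ be its product with $\Sigma$ and $\mathbb P^1$. Write the variety of $\mathfrak B^n\times\mathfrak B'$ as $W_0\times\mathbb P^1$, and its algebraic class as $z_1f$, where now $f$ is the fibre class of this last factor. The cycle $z_1$ has dimension $j\ge1$, and codimension $e>j$ in $W_0$. The involution $\tau$ exchanging the factors of $\Sigma$ sends $z_1$ to $-z_1$.

Let $H$ be a very ample $\tau$-invariant class on $W_0$. There is a smooth connected $Z\subset W_0$ of class $Mz_1+M'H^e$, with $M,M'\neq0$. To see this, take a bundle of rank $N\ge e$ and total Chern class $1+Mz_1$, and twist it by a large multiple of $H$. The degeneracy locus of $N-e+1$ general sections has the required class, and it is smooth because $2e+2>\dim W_0$ [K2]. It is connected, being isomorphic to a positive-dimensional zero locus of a very ample bundle on $W_0\times\mathbb P^{N-e}$. Let also $Z^0$ be a smooth complete intersection of class $H^e$.

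Take the classes $A_i$ and $B_\lambda=(1-\lambda)B_0+\lambda B_1$ of Lemma 5. Multiply their $W_0$-components by a fixed large integer, and their $\mathbb P^1$-components by a rational $s>0$. For $s\ge s_0$, with $s_0$ independent of $\lambda$, Lemma 7 applies to the pairs
$$(Z\times0,\ \tau Z\times\infty)\qquad\text{and}\qquad(Z^0\times0,\ Z^0\times\infty).$$
Within each pair the two numbers $\kappa_a$ coincide. Call them $\kappa$ and $\kappa^0$. They do not depend on $s$, they have sign $(-1)^j$, and they are bounded away from $0$ and $\infty$ uniformly in $\lambda$.

The product of our classes has the form $\Omega_0+sf\Omega_1$. The equation $\Lambda(af)=m'+m''f$ reads
$$\Omega_0m'=0,\qquad s\Omega_1m'+\Omega_0m''=a.$$
So $\int a'f\cdot\Lambda(af)=\langle a',a\rangle/s$, where the form $\langle\ ,\ \rangle$ does not depend on $s$. By $\tau$-invariance, $\langle z_1,H^e\rangle=0$. Put
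$$u=2M^2\langle z_1,z_1\rangle,\qquad u'=2M'^2\langle H^e,H^e\rangle.$$
By the definition of a block,
$$u=c_1\,\frac{P_1(t)-P_0(t)}{P_\lambda(t)},$$
with $c_1\in\mathbb Q^\times$ independent of $\lambda$.

Lemma 7 says that
$$(\kappa-u/s)(\kappa-u'/s)\qquad\text{and}\qquad\kappa^0\big(\kappa^0-u'/(M'^2s)\big)$$
are good for all rational $s\ge s_0$. The second shows that $1-\epsilon u'$ is good for all small rational $\epsilon$ of sign $(-1)^j$. The first then shows the same for $1-\epsilon u$.

So $P_{\lambda+\epsilon}(t)/P_\lambda(t)$ is good for all small rational $\epsilon$ of one fixed sign, uniformly in $\lambda$. Finitely many such steps join $0$ and $1$, in one direction or the other. ∎

*Proof of Proposition 1.* In every $\mathbb Q_\ell$, the set of $w$ for which $1+w^2$ is not a square is open and non-empty. Therefore:
$$\text{if }w\in\mathbb Q_\ell\text{ and }1+a^2w^2\text{ is a square for all }a\in\mathbb Q,\text{ then }w=0.\tag{7.1}$$

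Suppose that $y_\ell=0$ for all $\ell\ne p$. The rational number $r$ attached to the good element $1+a^2y^2$ is a square at every $\ell\ne p$, hence a square. So $y_p=0$ by (7.1). It follows that identities in $R$ can be checked away from $p$. Thus, for every $y\in R$,
$$1+y^2=rs^2\qquad\text{with }r\in\mathbb Q^\times,\ s\in R^\times.\tag{7.2}$$

Let $\mathbb T$ be the norm one torus of $\mathbb Q(i)$. Let $\mathcal U\subset\mathbb T(R)$ be the set of products of an element of $\mathbb T(\mathbb Q)$ with some $u=(1+iy)/(1-iy)$, $y\in R$. We show that each such $u$ is, up to $\mathbb T(\mathbb Q)$, the square of an element of $\mathcal U$.

In (7.2), $r$ is a norm from $\mathbb Q(i)$ at every finite place. By reciprocity and the Hasse principle, $r=\varrho\bar\varrho$ with $\varrho\in\mathbb Q(i)$. Put $u_1=(1+iy)/(s\varrho)$. Then $u_1\in\mathbb T(R)$ and $u_1^2=u\bar\varrho/\varrho$.

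Choose $\theta\in\mathbb T(\mathbb Q)$ with $\theta^2\bar\varrho/\varrho$ close to $-1$ and different from it. Then $1-\theta^2u_1^2$ is a unit times $y+C$, with $|C|$ large. By Lemma 8(1), $1+\theta u_1$ is a unit. Hence $\theta u_1=(1+iy_1)/(1-iy_1)$ with $y_1\in R$, and $u_1\in\mathcal U$.

Iterating, we get $u\in\mathbb T(\mathbb Q)\,\mathbb T(R)^{2^n}$ for every $n$. By Gabber's theorem [Ga], hard Lefschetz holds with $\mathbb Z_\ell$-coefficients for almost all $\ell$. So $R$ is contained in the ring $\mathbb A_f$ of finite adeles. We have
$$\mathbb T(\mathbb A_f)/\mathbb T(\mathbb Q)=\mathbb T(\hat{\mathbb Z})/\mu_4,$$
and this group maps to the pro-$2$ group $\mathbb T(\mathbb Z_2)/\mu_4$. The image of $u$ is infinitely $2$-divisible, hence trivial. Thus the $2$-adic component of $u$ is rational, and so is that of $y$.

Finally, subtracting a rational number, suppose that this component of $y$ is $0$. Apply (7.2) to $ay$ with $a\in\mathbb Q$. The $2$-adic component of $s$ is rational, so $r$ is a square. By (7.1), $y=0$. ∎

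## 8. Positivity

Let $P\subset H^n(X)$ be the primitive part, where $n>0$ is even, and put $r=d-n$. Define
$$B(a,a')=(-1)^{n/2}\int L^raa'.$$
A symmetric algebraic class $\gamma\in(L^rP)^{\otimes2}$ defines a self-adjoint motivated operator $S=L^{-r}\gamma$ on $P$. By Proposition 1, its characteristic polynomial is rational.

**Lemma 9.** *The roots of this polynomial are real.*

*Proof.* If $a$ is an eigenvector, then $a\otimes1+1\otimes a$ satisfies (5.2) on $X\times X$. Here $Z$ is a rational multiple of $\gamma$, and $x$ is the eigenvalue.

The scalars $x\in\bar{\mathbb Q}_\ell$ that occur in (5.2) with $m\ne0$ form a $\mathbb Q$-vector space. Indeed, on a product we can use $m_1\otimes m_2$ and a combination of $Z_1\otimes L_2^{r_2}$ and $L_1^{r_1}\otimes Z_2$. So a primitive element $x$ of the splitting field occurs.

If this Galois field is not totally real, then $t=b+cx$ has no real conjugate. By Pólya's theorem, $t$ is then a root of a rational polynomial with all coefficients positive. By Lemma 5, a product of ample classes kills a non-zero tensor power of $m$. This contradicts (5.1). ∎

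**Lemma 10.** *Let $m\in P$ be the vector of a datum. If $B(m,m)\ge0$, then $B(Sm,Sm)\ge0$.*

*Proof.* Put $g(\lambda)=B(m,(\lambda-S)^{-1}m)\in\mathbb Q(\lambda)$. Adding a multiple of $z\otimes z$ to $\gamma$ changes the characteristic polynomial to
$$\det(\lambda-S)\,(1-a\,g(\lambda)),$$
with $a$ an arbitrary rational number. By Lemma 9 and continuity, this has only real roots for every real $a$.

If $g\ne0$, the open mapping theorem shows that $g$ takes no real value on the upper half plane. So in all cases $g=\sum w_i/(\lambda-\lambda_i)$, where the $\lambda_i$ are real and the $w_i$ have a common sign. Now $B(m,m)=\sum w_i$ and $B(Sm,Sm)=\sum w_i\lambda_i^2$. ∎

*Proof of Proposition 2.* Let $m$ be the vector of a datum on $X_1$, with $B(m,m)\ge0$. Let $\xi$ be a primitive class on $X_2$. Suppose that $L_2^{r_2}\xi=\gamma_0(m)$ for an algebraic correspondence $\gamma_0$. We show that $B(\xi,\xi)\ge0$.

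Multiplying by powers of $\Sigma$, we may assume that $m$ and $\xi$ have the same positive degree. Replace $\gamma_0$ by its relevant Künneth component, and apply $\sharp$ to both factors. This replaces $m,\xi$ by $m\otimes1,\xi\otimes1$, and makes $\gamma_0$ killed by the polarization in each factor. These operations change $B$ only by positive constants.

On $X=X_1\times X_2$, embed the two factors of $\gamma_0$ by $a\mapsto a\otimes\mathrm{pt}$ and $a'\mapsto\mathrm{pt}\otimes a'$, and put $\gamma=\gamma_0+{}^t\gamma_0$. Then $S(m\otimes1)$ is a non-zero rational multiple of $1\otimes\xi$. Lemma 10 gives the assertion.

Apply this first with $X_1$ a point, $m=1$, and $\gamma_0$ the class $z$ of a datum. It shows that the vector of every datum has non-negative square. By Lemma 4(1), a second application gives the same for every primitive motivated class. ∎

This proves Propositions 1 and 2, and with them Theorems 1 and 2.
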